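\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[centering,margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Ac{\mathcal A}
\def\Cc{\mathcal C}
\def\Dc{\mathcal D}
\def\Fc{\mathcal F}
\def\Oc{\mathcal O}
\def\Pc{\mathcal P}
\def\Tc{\mathcal T}
\def\Vc{\mathcal V}
\def\Sg{\mathfrak S}
\def\mg{\mathfrak m}
\def\ug{\mathfrak u}
\def\Ff{\mathsf F}
\def\Tt{\mathsf T}
\def\one{\mathbf 1}
\def\Sk{\operatorname{Sk}}
\def\St{\mathrm{St}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\ch{\operatorname{ch}}
\def\tr{\operatorname{tr}}
\def\Spec{\operatorname{Spec}}

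\begin{document}

\title[Skein algebras of closed surfaces at roots of unity]{Skein algebras of closed surfaces at roots of unity: \\ the remaining irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We complete the classification of irreducible representations of the Kauffman bracket skein algebra of a closed surface of genus $g$, when $A^2$ is a root of unity of odd order $N\ge3$. The case left open by earlier work is that of a central classical shadow. We show that each such shadow belongs to exactly $g+1-\lceil (g-1)/N\rceil$ irreducible representations, one of which is the Witten--Reshetikhin--Turaev representation. We construct the others and give a closed formula for their dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The Kauffman bracket skein algebra $\Sk(\Sigma)$ of an oriented surface is spanned by framed links in $\Sigma\times[0,1]$, modulo the Kauffman relations with a parameter $A\in\C^\times$. It quantizes the $SL_2$ character variety of $\Sigma$. Throughout the paper $\Sigma$ is closed of genus $g\ge1$, and $A^2$ is a root of unity of odd order $N\ge3$. The algebra is then a finite module over its center.

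In~\cite{BW16a}, Bonahon and Wong began the classification of its irreducible representations, by attaching to each of them a point of the character variety called the \emph{classical shadow}. They showed that every point occurs~\cite{BW19}. Frohman, Kania-Bartoszynska and L\^e proved that a generic point is the shadow of a unique irreducible representation~\cite{FKL19}, which for $g\ge2$ has dimension $N^{3g-3}$. This was extended to all irreducible characters by Ganev, Jordan and Safronov~\cite{GJS25}, and to the reducible non-central ones by Karuo and Korinman~\cite{KK22}. There remain the $2^{2g}$ \emph{central} characters, which come from homomorphisms $\pi_1\Sigma\to\{\pm1\}$. They are the shadows of the Witten--Reshetikhin--Turaev representation $\Vc_g$ and of its twists by signs~\cite{BW16b}. The torus can be handled directly, see e.g.~\cite{Yu23}. For $g\ge2$, to our knowledge, even the number of irreducible representations with a central shadow was unknown.

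In the present paper we settle the central case in every genus. Our construction resembles in part the treatment of the closed genus 2 surface in~\cite{ACD24}. There the surface is cut along disjoint curves, and the open and closed curves in a cylinder around each of them act on a space of functions. The algebra of the surface is assembled from these local operators and studied through the eigenspaces of the length operators of the cutting curves. The quiver $X_7$ of~\cite{ACD24} is special to genus 2; here we work at a root of unity and describe the open curves by stated skeins instead of cluster variables.

At a root of unity, the space of functions attached to a cylinder has a quotient $R$ of dimension $N^3$. The eigenvalues of the length operator on $R$ collide in pairs, except for the eigenvalue $-2$, which belongs to the Steinberg module. The main idea is to sort irreducible representations according to whether they see this exceptional color. Those that do not are governed by the semisimple TQFT. Those that do extend to surfaces with points colored by projective modules, and there the operators coming from $g$ cylinders fill out the matrix algebra of $W=R^{\otimes g}$. The classification thus becomes a question about direct summands of $W$, and the answer is read off from a joint eigenspace of the $g$ length operators.

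Our main result is Theorem~\ref{thm:main}. It states that the irreducible representations with a given central shadow are $\Vc_g$ and a series
$$
E_j, \qquad 0\le j\le (g-1)(N-1)/N.
$$
Our second result, Theorem~\ref{thm:dim}, computes the dimension of $E_j$. In genus 2, for example, there are exactly two representations, of dimensions $(N^3-N)/24$ and $(11N^3+N)/12$. In Section~\ref{sec:mcg} we show that the mapping class group acts projectively on each $E_j$. We do not treat the case where $A^2$ has even order.

Several ingredients come from elsewhere. The decomposition into handles goes back to Alekseev~\cite{Ale95}, and the matrix algebra is supplied by~\cite{GJS25}. We fill in a boundary component as in~\cite{BBJ18}. Skein categories with projective colors are studied in~\cite{BH24}, and Proposition~\ref{prop:M} is close in spirit to the invertibility theorem of~\cite{Kin24}. The dimension formula uses Ostrik's decomposition of the adjoint representation of the small quantum group~\cite{Ost97}.

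\section{Quantum $SL_2$ at an odd root of unity}

In this section we collect the representation theory that we need. The skein algebras for $A$ and $-A$ are isomorphic~\cite{Bar99}, so we may assume that $A$ is a primitive $N$-th root of unity. We choose $A^{1/2}$ of order $N$ as well, and set $q=A^2$ and $G=SL_2(\C)$.

\subsection{Tilting modules}
Let $U$ be the divided power form of $U_q(\mathfrak{sl}_2)$, let $\ug\subset U$ be the small quantum group, of dimension $N^3$, and let $\Oc_q$ be the quantized coordinate ring of $G$. By a $U$-module we mean a locally finite module of type 1, that is, an $\Oc_q$-comodule. The finite-dimensional ones form a braided category $\Cc$, with braiding $c$ and monodromy $\mu_{X,Y}=c_{Y,X}c_{X,Y}$. We write $L(m)$, $\nabla(m)$ and $\Tt(m)$ for the simple, dual Weyl and indecomposable tilting modules of highest weight $m$, and put $V=L(1)$. The following facts are standard, see~\cite{And92,AT17}.

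\begin{enumerate}
\item[(T1)] The category $\Tc$ of tilting modules is obtained from the Temperley--Lieb category by adding direct sums and summands. We have $\Tt(m)=L(m)$ for $m\le N-1$, and $\Tt(m+m')$ is a summand of $\Tt(m)\otimes\Tt(m')$.

\item[(T2)] The category $\Cc$ has enough projectives. They coincide with the injectives, they are the direct sums of the $\Tt(m)$ with $m\ge N-1$, and they form a tensor ideal $\Pc$. The Steinberg module $\St=L(N-1)$ satisfies
\begin{equation}
\label{eq:StSt}
\St\otimes\St\simeq\Tt(N-1)\oplus\Tt(N+1)\oplus\dots\oplus\Tt(2N-2).
\end{equation}

\item[(T3)] The quantum Frobenius map identifies $G$-modules with $U$-modules on which $\ug$ acts trivially. The irreducible $G$-module of dimension $k+1$ becomes $\Ff_k=L(Nk)$. Its injective hull is $\Tt(2N-2+Nk)\simeq P_0\otimes\Ff_k$, where $P_0=\Tt(2N-2)$.

\item[(T4)] The quotient $\Tc/\Pc$ is semisimple, with simple objects $L(0),\dots,L(N-2)$ and the Verlinde fusion rules. In particular, $\epsilon=L(N-2)$ satisfies $\epsilon\otimes L(a)\simeq L(N-2-a)$ there. The objects with even $a$ span a modular category $\Dc$.
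\end{enumerate}

The monodromy $\mu_{V,L(m)}$ multiplies the product of highest weight vectors by $q^m$, and it is the identity when $N$ divides $m$. Hence for a simple module $X$ we have
\begin{equation}
\label{eq:transparent}
\mu_{V,X}=1 \quad\Longleftrightarrow\quad X\simeq\Ff_k \ \text{ for some } k\ge0.
\end{equation}

\subsection{Invariants that factor through projectives}

\begin{defn}
For a $U$-module $M$, let $E(M)\subset\Hom_U(\one,M)$ be the space of maps that factor through an object of $\Pc$.
\end{defn}

Since projectives are injective, $E(M)$ is the image of the restriction map
$$
\Hom_U(P_0,M)\longrightarrow\Hom_U(\one,M).
$$

\begin{lemma}
\label{lem:summand}
We have $E(M\otimes\Ff_k)\ne0$ if and only if $\Tt(2N-2+Nk)$ is a direct summand of $M$.
\end{lemma}

\begin{proof}
By adjunction, a map $P_0\to M\otimes\Ff_k$ that is nonzero on $\one$ is the same as a map $P_0\otimes\Ff_k\to M$ that is nonzero on the simple socle $\Ff_k$. By (T3), the latter is the same as a split embedding.
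\end{proof}

To compute dimensions we regard $U$-modules as $\ug$-modules graded by weight. The grading may be shifted by $iN$, which multiplies the character by $z^{iN}$. Put $\chi_m(z)=z^m+z^{m-2}+\dots+z^{-m}$. Up to shift, the indecomposable graded projectives are $\St$ and the modules $\Tt(2N-2-a)$ with $0\le a\le N-2$. The latter have socle $L(a)$ and character $\chi_a+\chi_{2N-2-a}$. For a Laurent polynomial $f$, let $\varphi(f)$ be the constant term of $(1-z^{-2})f$. Then
\begin{equation}
\label{eq:phi}
\varphi\big(z^{iN}\chi_m\big)=\delta_{m,-iN}-\delta_{m+2,iN}.
\end{equation}

\begin{lemma}
\label{lem:dim}
Suppose that $M\in\Cc$ decomposes as a graded $\ug$-module into $Q\oplus M'$, where $Q$ is projective and $M'$ is semisimple without projective summands. Suppose also that $\ch M'$ is invariant under $z\mapsto z^{-1}$. Then $\dim E(M)=\varphi(\ch M-\ch M')$.
\end{lemma}

\begin{proof}
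Let $E_\ug$ be the image of the map of $G$-modules $\Hom_\ug(P_0,M)\to\Hom_\ug(\one,M)$. As $G$ is reductive, $E(M)=E_\ug^G$. A map from $P_0$ to a semisimple module kills the socle, so $E_\ug=\Hom_\ug(\one,Q)$. The weight $i$ subspace of $E_\ug$ therefore has dimension $n_i$, the multiplicity in $Q$ of $P_0$ shifted by $iN$. This gives $\dim E(M)=n_0-n_2$.

Let $n_i'$ be the multiplicity in $Q$ of $\Tt(N)$ shifted by $iN$. By~\eqref{eq:phi},
$$
\varphi(\ch Q)=n_0-n_2+n'_{-1}-n'_1.
$$
The indecomposable graded projectives have distinct highest weights, so their characters are linearly independent. Since $\ch Q$ is invariant under $z\mapsto z^{-1}$, we get $n'_{-1}=n'_1$.
\end{proof}

\section{Skein algebras and skein categories}

We now recall the skein theory of closed and open curves, and translate it into the language of $U$-modules. In all skein algebras the product $xy$ places $x$ above $y$.

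\subsection{Closed curves}
Let $T_n$ and $S_n$ be the Chebyshev polynomials, normalized by $T_n(z+z^{-1})=z^n+z^{-n}$ and $S_n(z+z^{-1})=\chi_n(z)$. For a simple closed curve $\gamma$, the element $T_N(\gamma)$ is central in $\Sk(\Sigma)$. On an irreducible representation it acts by $\pm\tr\rho(\gamma)$, where $\rho\colon\pi_1\Sigma\to G$ represents the classical shadow~\cite{BW16a}. The sign depends only on $\gamma$ and on a spin structure, and changing the spin structure multiplies $\rho$ by a central character.

A class $s\in H^1(\Sigma;\Z/2)$ defines the \emph{sign automorphism} $\gamma\mapsto(-1)^{s(\gamma)}\gamma$. These automorphisms permute the central shadows simply transitively, so it is enough to study the trivial shadow.

The $SO(3)$ TQFT of~\cite{BHMV95} gives an irreducible representation with a central shadow~\cite{BW16b}. We denote by $\Vc_g$ its twist with trivial shadow. Its dimension is
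$$
d_g=\Big(\frac N4\Big)^{g-1}\sum_{m=1}^{(N-1)/2}\Big(\sin\frac{2\pi m}{N}\Big)^{2-2g}.
$$

\subsection{Open curves}
Let $\Sg$ be a compact connected oriented surface with one marked point on its boundary. The \emph{stated skein algebra} $B(\Sg)$ of~\cite{Le18} is spanned by tangles whose endpoints lie on the vertical segment over the marked point and are labelled by vectors of $V$. We list tensor factors by height, from top to bottom. Then $B(\Sg)$ is an algebra in the category of $U$-modules, and a tangle with $n$ endpoints defines a $U$-linear map $V^{\otimes n}\to B(\Sg)$, see~\cite{CL22,Hai22}.

We use the following results of~\cite{KQ24,BL22}. The $N$-fold parallel copies of stated arcs generate a central subalgebra $Z(\Sg)$, and $B(\Sg)$ is a finite module over it. Given a spin structure, we have
$$
Z(\Sg)\simeq\Oc\big(\Hom(\pi_1\Sg,G)\big).
$$
Here the parallel copies of an arc correspond, up to sign, to the matrix entries of its holonomy, and $U$ acts through the conjugation action of $G$. The element $T_N(\gamma)$ lies in $Z(\Sg)$ and corresponds to $\pm\tr\rho(\gamma)$, with the same sign as above. These traces, for simple $\gamma$, generate $Z(\Sg)^G$.

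The \emph{skein category} $\Ac(\Sg)$ has the same objects as $\Tc$. Its morphisms $V^{\otimes m}\to V^{\otimes n}$ are skeins in $\Sg\times[0,1]$ with $m$ endpoints on the top and $n$ on the bottom, placed in a row next to the marked point. This definition extends to direct sums and summands. The following lemma is familiar for generic $q$, see~\cite{Hai22}. We include the argument at a root of unity.

\begin{lemma}
\label{lem:hom}
The skein module of tangles in $\Sg\times[0,1]$ with $n$ endpoints on the marked segment is isomorphic to $\Hom_U(V^{\otimes n},B(\Sg))$.
\end{lemma}

\begin{proof}
The skein module has a basis of crossingless diagrams without trivial loops. Each of them is uniquely the composition of a diagram $\delta$ without trivial arcs, having $m$ endpoints say, with a Temperley--Lieb diagram $V^{\otimes n}\to V^{\otimes m}$ made of caps and through strands. Filter both the skein module and $B(\Sg)$ by $m$.

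By the basis theorem of~\cite{Le18}, the $m$-th graded piece of $B(\Sg)$ is a direct sum over $\delta$ of copies of $V^{\otimes m}$ modulo the images of cups. This quotient is $\nabla(m)$. Since $V^{\otimes n}$ is tilting, $\operatorname{Ext}^1_U(V^{\otimes n},\nabla(m))=0$, so $\Hom_U(V^{\otimes n},-)$ is exact on the filtration. Moreover, the diagrams made of caps and through strands form a basis of $\Hom_U(V^{\otimes n},\nabla(m))$, see~\cite{AST18}. Thus the natural map is an isomorphism on each graded piece.
\end{proof}

Bending all endpoints towards the marked segment, we obtain
\begin{equation}
\label{eq:hom}
\Hom_{\Ac(\Sg)}(X,Y)=\Hom_U\big(X,B(\Sg)\otimes Y\big), \qquad X,Y\in\Tc.
\end{equation}
A cup at the marked segment is the coevaluation map, so composition of tangles corresponds to composition of maps between the free modules $B(\Sg)\otimes X$. Adding a vertical strand of color $Y'$ between a tangle $f$ and the boundary corresponds to $f\mapsto f\otimes1_{Y'}$.

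A \emph{module} over a linear category is a contravariant linear functor to vector spaces. We call a $B(\Sg)$-module $M$ \emph{equivariant} if it is a $U$-module and the action map is $U$-linear. By~\eqref{eq:hom}, such an $M$ defines an $\Ac(\Sg)$-module
$$
\Fc_M(Y)=\Hom_U(Y,M).
$$

\subsection{Filling in the boundary}
Let $\Sigma^*$ be the complement of an open disc in $\Sigma$, with one marked point, and set $B=B(\Sigma^*)$ and $Z=Z(\Sigma^*)$. The skein category $\Ac(\Sigma)$ is defined using the same row of endpoints as $\Ac(\Sigma^*)$. The value at $\one$ of an $\Ac(\Sigma)$-module is a left $\Sk(\Sigma)$-module.

Let $\pi\colon V\to B\otimes V$ be the strand that travels once around $\partial\Sigma^*$. In $\pi\otimes1_Y$ it encircles both the boundary and the strand $Y$. For a suitable direction and framing of $\pi$, we therefore have in $\Ac(\Sigma)$ the relations
\begin{equation}
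\label{eq:slide}
\pi\otimes1_Y=\mu_{V,Y}, \qquad Y\in\Tc.
\end{equation}
These relations present $\Ac(\Sigma)$ as a quotient of $\Ac(\Sigma^*)$. Indeed, a generic isotopy in $\Sigma\times[0,1]$ crosses the vertical line over the center of the disc finitely many times, one strand at a time. If we gather all the other strands at that height into an object $Y$, the crossing becomes an instance of~\eqref{eq:slide}.

\begin{defn}
An equivariant $B$-module $M$ is \emph{closed} if for all $Y\in\Cc$ and all $U$-linear maps $\phi\colon V\otimes Y\to M$, the composite
$$
\pi^*\phi\colon V\otimes Y\xrightarrow{\ \pi\otimes1\ }B\otimes V\otimes Y\xrightarrow{\ 1\otimes\phi\ }B\otimes M\longrightarrow M
$$
equals $\phi\circ\mu_{V,Y}$.
\end{defn}

Both sides are natural in $Y$, so it suffices to check the condition for $Y\in\Pc$. It follows that $M$ is closed if and only if $\Fc_M$ descends to $\Ac(\Sigma)$. It also follows that a quotient of a closed module is closed, because $V\otimes Y$ is projective for $Y\in\Pc$.

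\section{Representations built from cylinders}

In this section we begin with a single cutting curve, pass to $\Sigma^*$, and then return to the closed surface.

\subsection{Cylinder}
A cylinder with a marked point on each boundary component becomes a one-holed torus when its two marked points are merged. Let $\alpha$ be the core of the cylinder, and fill the torus by a solid torus in which $\alpha$ bounds a disc. The stated skein module of this solid torus is $\Oc_q$ with the adjoint action of $U$, see~\cite{CL22}. An arc through the handle colored by $X\in\Tc$ corresponds to a matrix coefficient of $X$.

Open and closed curves in the cylinder thus act on a space of functions. In particular, the \emph{length operator} $\alpha$ encircles the arc, and so acts on the matrix coefficients of $L(a)$, for $0\le a\le N-1$, by the scalar
$$
-q^{a+1}-q^{-a-1}.
$$
The eigenvalues for $a$ and $N-2-a$ coincide. The one remaining eigenvalue is $-2$, and it corresponds to $\St$.

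Let $\Oc(G)^+$ be the augmentation ideal of the Frobenius subalgebra $\Oc(G)\subset\Oc_q$. The quotient
$$
R=\Oc_q/\Oc(G)^+\Oc_q
$$
is dual to the adjoint representation $\ug$. The PBW basis of $\ug$ gives
\begin{equation}
\label{eq:chR}
\ch R=N\chi_{N-1}^2.
\end{equation}
Since $\St$ is simple over $\ug$, its matrix coefficients stay linearly independent in $R$. They span an injective submodule, so we arrive at the following.

\begin{lemma}
\label{lem:cyl}
The $U$-module $R$ has a direct summand isomorphic to $\St\otimes\St$, on which the length operator acts by $-2$.
\end{lemma}

\subsection{Surface with one boundary component}
Let $H=D\times[0,1]$ be a handlebody bounded by $\Sigma$, where $D\subset\Sigma^*$ is a disc with $g$ holes containing the marked point. Let $\alpha_1,\dots,\alpha_g$ be the meridians of its handles. The stated skein module of $H$ is $B(D)$. By~\cite{CL22}, it is the braided tensor product of $g$ copies of the module $\Oc_q$ above, one for each cylinder.

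Gluing a collar to $H$ makes $B(D)$ an equivariant $B$-module, generated by the empty skein. By Lemma~\ref{lem:hom}, the space $\Fc_{B(D)}(Y)$ is the skein module of $H$ with endpoints $Y$. The category $\Ac(\Sigma^*)$ acts on these spaces through $\Ac(\Sigma)$, so $B(D)$ is closed.

The subalgebra $Z(D)=\Oc(G)^{\otimes g}$ is central in $B$. Dividing $B(D)$ by its augmentation ideal, we obtain a closed module
$$
W\simeq R^{\otimes g}
$$
of dimension $N^{3g}$, on which $\alpha_i$ acts as the length operator in the $i$-th factor.

The algebra $Z$ is generated by $Z(D)$ and by parallel copies of stated meridian arcs. The latter are trivial in $H$, so they act by scalars on the empty skein, and hence on all of $W$. Thus the annihilator of $W$ in $Z$ is a maximal ideal $\mg$. It is $G$-stable, so it is a central point of $\Hom(\pi_1\Sigma^*,G)$. We fix the spin structure so that $\mg$ is the trivial homomorphism.

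We now use the following theorem of~\cite{GJS25}, see~\cite{KK22} for its formulation in terms of stated skeins. The fiber of $B$ at a point of $\Spec Z$ whose boundary holonomy lies in the big Bruhat cell is a matrix algebra of size $N^{3g}$. This applies to $\mg$, and comparing dimensions we obtain an equivariant isomorphism
\begin{equation}
\label{eq:matrix}
B/\mg B\simeq\End(W)=W\otimes W^*.
\end{equation}
By Morita theory, the functor $X\mapsto W\otimes X$ is an equivalence from $U$-modules to equivariant $B$-modules killed by $\mg$.

\begin{prop}
\label{prop:M}
The simple closed $B$-modules on which $Z^G$ acts by evaluation at $\mg$ are the modules $W\otimes\Ff_k$ with $k\ge0$. They are pairwise non-isomorphic. Moreover, $Z^G$ acts by scalars on every simple equivariant $B$-module.
\end{prop}

\begin{proof}
Let $M$ be a simple equivariant module. It is finitely generated over $Z$, and its support is closed and $G$-stable, so the support contains a closed orbit. Let $I\subset Z$ be the ideal of this orbit. Then $IM$ is an equivariant submodule, and it is proper by Nakayama's lemma. Hence $IM=0$, and $Z^G$ acts by evaluation on the orbit. Invariant functions separate closed orbits, so this is evaluation at $\mg$ only if $I=\mg$. In that case $M\simeq W\otimes X$ for a unique simple $U$-module $X$.

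It remains to decide when $W\otimes X$ is closed. Let $X'\simeq X$ be the dual of $X$. The adjunction
$$
\Hom_U(V\otimes Y,W\otimes X)=\Hom_U(V\otimes Y\otimes X',W)
$$
commutes with $\pi^*$. Since $W$ is closed, $\pi^*$ acts on the right hand side by composition with
$$
\mu_{V,Y\otimes X'}=(c_{Y,V}\otimes1)(1_Y\otimes\mu_{V,X'})(c_{V,Y}\otimes1).
$$
The module $W\otimes X$ is closed exactly when this agrees with composition with $\mu_{V,Y}\otimes1$. Equivalently, for every $Y$, every map $Y\otimes V\otimes X'\to W$ must vanish on the image of $1_Y\otimes(\mu_{V,X'}-1)$.

This holds if $\mu_{V,X'}=1$. Conversely, taking $Y=W\otimes(V\otimes X')^*$ and the evaluation map shows that it forces $\mu_{V,X'}=1$. We conclude by~\eqref{eq:transparent}.
\end{proof}

\subsection{Closed surface of genus $g$}
Recall that restriction to a full subcategory of a linear category gives a bijection from the simple modules that do not vanish on the subcategory to the simple modules over it. In particular, every irreducible representation of $\Sk(\Sigma)$ has the form $\Fc(\one)$ for a unique simple $\Ac(\Sigma)$-module $\Fc$. We call the representation \emph{regular} if $\Fc$ vanishes on $\Pc$, and \emph{singular} otherwise.

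\begin{lemma}
\label{lem:regular}
The only regular irreducible representation with trivial shadow is $\Vc_g$.
\end{lemma}

\begin{proof}
The TQFT spaces of surfaces with colored points form an $\Ac(\Sigma)$-module vanishing on $\Pc$. Hence $\Vc_g$ is regular.

Let $\Fc(\one)$ be any regular irreducible representation. A skein with a strand of projective color factors through an object of $\Pc$, as one sees by cutting it at the height of that strand. So $\Sk(\Sigma)$ acts through the skein algebra of $\Tc/\Pc$, which receives a homomorphism from the skein algebra $\Sk_\Dc(\Sigma)$ of $\Dc$. In particular, $S_{N-1}(\gamma)$ acts by zero for every simple closed curve $\gamma$.

Modulo $S_{N-1}$ we have $T_N\equiv-2S_{N-2}$ and $S_1\equiv S_{N-2}S_{N-3}$. Therefore
$$
\gamma=-\tfrac12\,T_N(\gamma)\,S_{N-3}(\gamma) \qquad\text{on } \Fc(\one).
$$
The scalar $T_N(\gamma)$ is prescribed by the shadow, and $S_{N-3}(\gamma)$ lies in $\Sk_\Dc(\Sigma)$ because $N-3$ is even. Simple closed curves generate $\Sk(\Sigma)$. Thus $\Fc(\one)$ is irreducible over $\Sk_\Dc(\Sigma)$, and is determined by this structure together with its shadow. Finally, the completed skein category of a closed surface with colors in a modular category is equivalent to vector spaces~\cite{KT22}. So $\Sk_\Dc(\Sigma)$ is a matrix algebra, and has only one irreducible representation.
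\end{proof}

\begin{lemma}
\label{lem:singular}
The assignment $M\mapsto E(M)$ is a bijection from the isomorphism classes of simple closed $B$-modules with $E(M)\ne0$ to those of singular irreducible representations of $\Sk(\Sigma)$.
\end{lemma}

\begin{proof}
The modules $B\otimes P$ with $P\in\Pc$ are finitely generated projective objects that generate the category of equivariant $B$-modules. By~\eqref{eq:hom} and Morita theory, $M\mapsto\Fc_M|_\Pc$ is an equivalence from this category to the category of modules over the full subcategory of $\Ac(\Sigma^*)$ on $\Pc$. Closedness can be checked on $\Pc$, so the closed modules are exactly those for which $\Fc_M|_\Pc$ descends to $\Sigma$. Hence simple closed modules $M$ correspond bijectively to simple $\Ac(\Sigma)$-modules $\Fc$ that do not vanish on $\Pc$.

Let us compute $\Fc(\one)$. A nonzero map $Y\to M$ remains nonzero after composition with a projective cover of $Y$. So every nonzero submodule of $\Fc_M$ is nonzero on $\Pc$, and therefore contains the submodule generated by $\Fc_M|_\Pc$. The latter is thus simple, and is isomorphic to $\Fc$. Its value at $\one$ is spanned by the composites
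$$
\one\longrightarrow B\otimes P\longrightarrow M, \qquad P\in\Pc,
$$
in which the second map is $B$-linear. Such a composite factors through $B'\otimes P$ for a finite-dimensional $B'\subset B$, and this object is projective. Conversely, every map $\one\to P\to M$ is such a composite. Hence $\Fc(\one)=E(M)$.
\end{proof}

Define
$$
E_j=E(W\otimes\Ff_{2j}), \qquad j\ge0.
$$

\begin{theorem}
\label{thm:main}
Let $\Sigma$ be a closed surface of genus $g\ge1$, and let $A^2$ have odd order $N\ge3$. The irreducible representations of $\Sk(\Sigma)$ with trivial classical shadow are
$$
\Vc_g \qquad\text{and}\qquad E_j, \quad 0\le j\le\frac{(g-1)(N-1)}{N}.
$$
They are pairwise non-isomorphic. On each of these $E_j$ the curves $\alpha_1,\dots,\alpha_g$ have a joint eigenvector with eigenvalue $-2$, while on $\Vc_g$ no simple closed curve has eigenvalue $\pm2$.
\end{theorem}

\begin{proof}
The shadow of $E(M)$ is given by the action of $Z^G$ on $M$. By Lemmas~\ref{lem:regular} and~\ref{lem:singular} and Proposition~\ref{prop:M}, the representations in question are $\Vc_g$ and the nonzero spaces $E(W\otimes\Ff_k)$, without repetitions. By Lemma~\ref{lem:summand}, we must determine when $\Tt(2N-2+Nk)$ is a summand of $W$.

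By~\eqref{eq:chR}, the weights of $W$ are even and at most $2g(N-1)$. It is therefore necessary that $k=2j$ and $2N-2+2jN\le2g(N-1)$, which is the stated range.

For sufficiency, Lemma~\ref{lem:cyl} provides a summand $\St^{\otimes2g}\subset W$ on which all the $\alpha_i$ act by $-2$. Every even $m$ with $N-1\le m\le2g(N-1)$ is a sum of $g'$ even numbers between $N-1$ and $2N-2$, for some $1\le g'\le g$. By~\eqref{eq:StSt} and (T1), $\Tt(m)$ is then a summand of $\St^{\otimes2g'}$. This in turn is a summand of $\St^{\otimes2g}$, since $\St$ is a summand of $\St\otimes\St$. Hence for $j$ in the stated range
$$
0\ne E\big(\St^{\otimes2g}\otimes\Ff_{2j}\big)\subset E_j,
$$
and this subspace consists of joint eigenvectors. On $\Vc_g$ we have $S_{N-1}(\gamma)=0$, whereas $S_{N-1}(\pm2)=N$.
\end{proof}

Combining this with the results of~\cite{GJS25,KK22} recalled in the introduction, we obtain the full classification.

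\begin{cor}
Let $g\ge2$. A non-central character is the shadow of exactly one irreducible representation of $\Sk(\Sigma)$, of dimension $N^{3g-3}$. A central character is the shadow of exactly $g+1-\lceil(g-1)/N\rceil$ irreducible representations, which are the twists of those in Theorem~\ref{thm:main} by a sign automorphism.
\end{cor}

\section{Dimension formulas}

The exceptional eigenspace of the length operators was enough to decide which $E_j$ are nonzero. To find their dimensions we need the whole of $R$.

\subsection{Arbitrary genus}
The main theorem of~\cite{Ost97} gives, for a certain graded projective module $Q$, an isomorphism of graded $\ug$-modules
\begin{equation}
\label{eq:ostrik}
R\simeq Q\oplus\bigoplus_{i=0}^{(N-3)/2}\Big(L(2i)^{\oplus2}\oplus\big(L(N-2-2i)\otimes\Ff_1\big)\Big)^{\oplus\left(\frac{N-1}{2}-i\right)}.
\end{equation}
The theorem is stated there for the adjoint representation, but the decomposition is self-dual.

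We now calculate modulo projective summands, using (T4). Put $K=\bigoplus_aL(a)\otimes L(a)$, where $a$ runs over $0,2,\dots,N-3$. The multiplicity of $L(2i)$ in $K$ is the number of even $a$ with $i\le a\le N-2-i$, which is $\frac{N-1}{2}-i$. So~\eqref{eq:ostrik} becomes
$$
R\simeq K\otimes\big(\one\oplus\one\oplus(\epsilon\otimes\Ff_1)\big).
$$
Let $d_g(a)$ be the multiplicity of $L(a)$ in $K^{\otimes g}$. It vanishes for odd $a$, and $d_g(0)=d_g$ by the Verlinde formula. Split the Laurent polynomial $\Lambda(y)=(y+2+y^{-1})^g$ into its even part $\Lambda_0$ and its odd part $\Lambda_1$. Since $\epsilon\otimes\epsilon\simeq\one$, the graded $\ug$-module $W$ is the direct sum of a projective module and a semisimple module $W'$ without projective summands, where
$$
\ch W'=\sum_{a}d_g(a)\Big(\chi_a(z)\,\Lambda_0(z^N)+\chi_{N-2-a}(z)\,\Lambda_1(z^N)\Big).
$$

Lemma~\ref{lem:dim} now applies to $M=W\otimes\Ff_{2j}$ and $M'=W'\otimes\Ff_{2j}$. By~\eqref{eq:phi}, only the term $a=0$ contributes to $\varphi(\ch M')$. It contributes $d_g$ times the difference of the coefficients of $y^0$ and $y^1$ in $\Lambda(y)\chi_{2j}(y)$. This difference is
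$$
\sum_{i=-2j}^{2j+1}(-1)^i\binom{2g}{g+i}=\binom{2g-1}{g+2j}-\binom{2g-1}{g+2j+1},
$$
as the sum telescopes by Pascal's rule. Taking $\ch W$ from~\eqref{eq:chR}, we arrive at the following formula.

\begin{theorem}
\label{thm:dim}
Let $b_j$ be the constant term of $(1-z^{-2})\,\chi_{N-1}(z)^{2g}\,\chi_{2j}(z^N)$. Then
$$
\dim E_j=N^g\,b_j-d_g\left[\binom{2g-1}{g+2j}-\binom{2g-1}{g+2j+1}\right].
$$
\end{theorem}

\subsection{Genera 1, 2 and 3}
For $g=1$ we have $b_0=1$ and $d_1=(N-1)/2$. We recover the two known representations of the skein algebra of the torus, of dimensions $(N\pm1)/2$. For $g=2$ we have $b_0=N$ and $d_2=(N^3-N)/24$, which gives:

\begin{cor}
In genus 2, each central character is the shadow of exactly two irreducible representations. Their dimensions are
$$
\frac{N^3-N}{24} \qquad\text{and}\qquad \frac{11N^3+N}{12}.
$$
\end{cor}

For $g=3$ there are three representations for every $N$. When $N=3$ we find $d_3=1$, $b_0=15$ and $b_1=4$, so their dimensions are $1$, $400$ and $107$.

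\section{Action of the mapping class group}
\label{sec:mcg}

A mapping class $f$ of $\Sigma$ acts on $\Sk(\Sigma)$ and permutes the central shadows. Composing it with a unique sign automorphism, we obtain an automorphism $\widehat f$ that fixes the trivial shadow. The assignment $f\mapsto\widehat f$ is a group homomorphism.

\begin{prop}
For $j$ as in Theorem~\ref{thm:main}, the space $E_j$ carries a unique projective representation of the mapping class group that intertwines the automorphisms $\widehat f$.
\end{prop}

\begin{proof}
Represent $f$ by a diffeomorphism of $\Sigma^*$ that fixes the boundary. Then $\widehat f$ lifts to an equivariant automorphism of $B$ preserving $\mg$. By~\eqref{eq:matrix}, the pullback of $W$ along it has the form $W\otimes X$, and $\dim X=1$. So $X$ is trivial, and $W\otimes\Ff_{2j}$ is isomorphic to its own pullback. The same is then true of $E_j$, and the claim follows from Schur's lemma.
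\end{proof}

\end{document}
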